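\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Err}{\mathrm{Err}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Formation and Stability of Solitary Waves]{On the Formation and Stability of Solitary Waves for the Cubic Half-Wave Equation}
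\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic half-wave equation
$$
i\pt_t u=\sqrt{-\Delta}\,u-|u|^2u,\qquad (t,x)\in\R\times\R .
$$
It has arbitrarily small traveling solitary waves, so some small solutions do not scatter. We prove that the formation of a localized traveling wave is the rule for small data. Every nonzero solution with small $L^2$-mass and $xu_0\in H^{1/2}(\R)$ converges weakly, along a sequence of points strictly inside the light cone, to a nonzero solution that stays localized for all times and moves with a speed $|v|<1$. The same holds for an open and dense set of small-mass data in the energy space.

Our second main result is the orbital stability in $H^{1/2}(\R)$, for all positive times, of sums of any number of ground state traveling waves, under an explicit condition on their speeds and frequencies. The proof needs neither uniqueness nor nondegeneracy of the profiles. Both results rest on a monotonicity formula for localized versions of the quantities $2E\pm P$.
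\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns the long-time behavior of solutions to the Cauchy problem
\be\tag{HW}\label{HW}
\left\{\begin{array}{l} i\pt_t u=|D|u-|u|^2u,\\
u(0,x)=u_0(x),\quad u_0\in H^{1/2}(\R),\end{array}\right.
\ee
where $D=-i\pt_x$ and $|D|=\sqrt{-\Delta}$. The equation is $L^2$-critical. Its mass, momentum and energy are
$$
M(u)=\int|u|^2\,dx,\qquad P(u)=\int\overline u\,Du\,dx,\qquad E(u)=\frac12\big(K(u)-V(u)\big),
$$
with $K(u)=\int\overline u\,|D|u\,dx$ and $V(u)=\frac12\int|u|^4\,dx$. By \cite[Appendix D]{KLR}, each $u_0\in H^s(\R)$ with $s\geq1/2$ has a unique maximal solution that is continuous in $H^s$. It conserves $M$, $P$ and $E$, and it exists as long as its $H^{1/2}$-norm stays bounded.

Free half-waves on the line move with speed $\pm1$. The nonlinear equation also has \emph{traveling solitary waves} $e^{i\omega t}Q(x-vt)$, whose profiles solve
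\be\label{eq:Q}
|D|Q+iv\pt_xQ+\omega Q-|Q|^2Q=0 .
\ee
Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed them for all $|v|<1$ and showed that their mass tends to zero as $|v|\to1$. Bellazzini, Georgiev, Lenzmann and Visciglia \cite{BGLV} proved that none exist for $|v|\geq1$. They also used fast traveling waves to disprove small data scattering in the energy space, for general powers and dimensions.

These counterexamples are special solutions, and they do not tell us what other small solutions do. The known descriptions of general small solutions hold on long but finite time intervals, on which the cubic Szeg\H{o} equation serves as an approximation; see \cite{GG,Po2} for the defocusing sign. For that integrable model, Pocovnicu \cite{Po1} proved that generic rational data resolve into solitons. For \eqref{HW} itself, a two-soliton solution was constructed in \cite{GLPR}, and recent work has addressed blowup \cite{Pa} and energy cascades \cite{Ch}. We prove two results about the dynamics as $t\to+\infty$.
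\begin{itemize}
\item Every small decaying solution, and a generic small solution in the energy space, forms a localized wave that is slower than light.
\item Suitably ordered trains of traveling solitary waves are stable in the energy space.
\end{itemize}

\subsection{Formation of Solitary Waves from Small Data}
We call a global solution $w\not\equiv0$ of \eqref{HW} a \emph{coherent wave with speed $v$} if there is a function $y(t)=vt+o(|t|)$, as $t\to\pm\infty$, such that
$$
\{w(t,\cdot+y(t)):t\in\R\}\quad\mbox{is precompact in }H^{1/2}(\R).
$$
Traveling solitary waves are the basic examples.

\begin{thm}\label{thm:form}
There exist a constant $m_0>0$ and an open and dense subset $\mathcal O$ of $\{u_0\in H^{1/2}(\R):M(u_0)<m_0\}$ with the following properties. The set $\mathcal O$ contains every $u_0$ with
$$
0<M(u_0)<m_0\quad\mbox{and}\quad xu_0\in H^{1/2}(\R).
$$
For each $u_0\in\mathcal O$, the solution $u$ of \eqref{HW} is global and the following holds.
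\begin{enumerate}
\item[(i)] $\inf_{t\geq0}\|u(t)\|_{L^4}>0$.
\item[(ii)] There are $\sigma<1$, times $t_n\to+\infty$, points $|x_n|\leq\sigma t_n$ and a coherent wave $w$ such that
$$
u(t_n+t,x_n+\cdot)\weakto w(t)\quad\mbox{weakly in $H^{1/2}(\R)$ for every $t\in\R$.}
$$
The speed of $w$ is $v=2E(w)/P(w)$, and it satisfies $0<|v|<1$.
\end{enumerate}
\end{thm}

\begin{remark}
A free half-wave tends weakly to zero along any sequence $|x_n|\leq\sigma t_n$ with $\sigma<1$. Hence no solution with $u_0\in\mathcal O$ scatters, even if one allows phase corrections. Smallness is required only for the scale-invariant quantity $M(u_0)$. The statement for $t\to-\infty$ follows by considering $\overline{u(-t,x)}$.
\end{remark}

\begin{remark}
The extraction of a compact solution from a non-scattering one goes back to Tao \cite{Ta} and to Duyckaerts, Kenig and Merle \cite{DKM}, for equations that have a small data scattering theory. No such theory is available here. The main point of Theorem \ref{thm:form} is that purely radiative behavior is excluded for \emph{all} small decaying data.
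\end{remark}

We briefly describe the proof. The conserved quantities
$$
H^\pm=2E\pm P
$$
will be called \emph{null energies}. The kinetic part of $H^-$ sees only waves that move to the left. Consider the portion of $H^-$ located to the right of a timelike curve. A left-moving wave that crosses the curve removes positive kinetic energy, and a right-moving wave that crosses it brings in negative potential energy. Both effects decrease this portion, up to errors that come from low frequencies. Once it is negative by more than these errors, it stays negative. If this never happens, the monotonicity forces $\|u(t)\|_{L^4}^4$ to decay so fast that the mass cannot remain inside the light cone. The two rates involved are both of order $1/t$, and small mass decides the comparison.

\subsection{Stability of Trains of Traveling Solitary Waves}
For $|v|<1$, let
\be\label{eq:GN}
T_v(u)=K(u)-vP(u),\qquad \cM(v)=\inf_{u\in H^{1/2}\setminus\{0\}}\frac{T_v(u)M(u)}{V(u)} .
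\ee
The infimum is attained, and $\cM(v)$ is comparable to $1-|v|$; see \cite{KLR} and \cite[Proposition 3.1, Lemma 3.1]{BGLV}. The \emph{ground states} with speed $v$ and frequency $\omega>0$ form the set
$$
\cG(v,\omega)=\Big\{Q:\ M(Q)=2\int_{-\infty}^0|Q|^2dx=\cM(v),\ \ T_v(Q)=V(Q)=\omega\cM(v)\Big\}.
$$
The half-line condition only fixes the position of $Q$. The set is nonempty by scaling, and the Euler--Lagrange equation of its elements is \eqref{eq:Q}. As an infimum of affine functions, $\cM$ is concave. We call a speed $v$ \emph{regular} if $0<|v|<1$ and $\cM$ is differentiable at $v$. All but countably many speeds in $(-1,1)$ are regular.

\begin{thm}\label{thm:train}
Let $v_1<\dots<v_N$ be regular speeds. Suppose that the frequencies $\omega_1,\dots,\omega_N>0$ satisfy
\be\label{eq:cone}
\frac{1-v_{j+1}}{1-v_j}<\frac{\omega_{j+1}}{\omega_j}<\frac{1+v_{j+1}}{1+v_j}\quad\mbox{for }1\leq j<N,
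\ee
and put $\cG_j=\cG(v_j,\omega_j)$. Then for every $\eps>0$ there are $\delta,L_0>0$ with the following property. If $Q_j\in\cG_j$, $a_{j+1}-a_j\geq L\geq L_0$ and
$$
\Big\|u_0-\sum_{j=1}^NQ_j(\cdot-a_j)\Big\|_{H^{1/2}}\leq\delta,
$$
then the solution $u$ of \eqref{HW} exists for all $t\geq0$. For each $t\geq0$ there are $Q_j^t\in\cG_j$ and $x_j(t)\in\R$ such that
$$
\Big\|u(t)-\sum_{j=1}^NQ^t_j(\cdot-x_j(t))\Big\|_{H^{1/2}}\leq\eps,\qquad |x_j(t)-a_j-v_jt|\leq\eps(L+t).
$$
\end{thm}

\begin{remark}
Condition \eqref{eq:cone} is open, and it holds for arbitrary speeds if the frequencies are equal. There is no restriction on the total mass, which may exceed the blowup threshold $\cM(0)$. At the other extreme, ground states satisfy $M+K\leq C(1-|v|+\omega)$. Thus, for every $N$, each neighborhood of $0$ in $H^{1/2}(\R)$ contains an open set of data whose solutions split into $N$ traveling waves, up to an arbitrarily small error.
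\end{remark}

\begin{remark}
The model for Theorem \ref{thm:train} is the work of Martel, Merle and Tsai \cite{MMT1,MMT2} on the generalized KdV and nonlinear Schr\"odinger equations. The use of almost monotone localized conservation laws is due to them and to Martel and Merle \cite{MM}; see \cite{KM} for a nonlocal equation. For half-wave equations, the only earlier result we know is a weak stability statement for two solitary waves \cite{Li}.
\end{remark}

The scheme of \cite{MMT1,MMT2} uses the flux of mass and the nondegeneracy of the profiles. For \eqref{HW}, mass flows in both directions, and nondegeneracy is not known for general speeds. We use instead that a piece of the solution with energy $E$ and momentum $P$ must have mass at least $\cM(2E/P)$. Under \eqref{eq:cone}, any small exchange of null energy that the monotonicity formula permits increases the total mass required by the pieces. Conservation of mass therefore forbids the exchange, and a compactness argument as in Cazenave and Lions \cite{CL} concludes the proof.

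\subsection{On Soliton Resolution}
Our results fall short of a soliton resolution theorem. We do not prove that the coherent wave in Theorem \ref{thm:form} is an exact traveling solitary wave, and we do not describe the rest of the solution. We also do not know whether \eqref{eq:cone} can be removed. Only the cubic equation on the line is treated.

\section{Monotonicity of Localized Null Energies}

We write $(f,g)=\int\overline fg\,dx$, use the unitary Fourier transform, and set $F=|u|^2u$. Let $u_\pm=\Pi_\pm u$ be the projections of $u$ onto positive and negative frequencies, and let $\Lambda_\pm=|D|\pm D=2|D|\Pi_\pm$. With the harmonic extensions $U_\pm(\cdot,y)=e^{-y|D|}u_\pm$, we define
$$
k_\pm(x)=\int_0^\infty|\nabla U_\pm(x,y)|^2\,dy,\qquad m_\pm(x)=\sup_{y>0}\,y\,|U_\pm(x,y)|^2,
$$
$$
k=k_++k_-,\qquad h_\pm=2k_\pm-\tfrac12|u|^4 .
$$
The maps $u\mapsto k_\pm$ are continuous from $H^{1/2}$ to $L^1$. By Plancherel's identity, the integrals of $k$, $k_+-k_-$ and $h_\pm$ are $K$, $P$ and $H^\pm$. The reflection $x\mapsto-x$ preserves \eqref{HW} and exchanges the signs $\pm$.

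We begin with a pointwise Gagliardo--Nirenberg inequality, proved in the manner of Hedberg \cite{He}.

\begin{lem}\label{lem:point}
For $u\in H^{1/2}(\R)$ and almost every $x$,
$$
m_\pm\leq\frac{M(u)}{4\pi},\qquad |u_\pm|^4\leq16\,m_\pm k_\pm,\qquad |u|^4\leq12\,M(u)\,k .
$$
\end{lem}

\begin{proof}
The first bound is the Cauchy--Schwarz inequality in Fourier space. For every $y>0$,
$$
|u_\pm(x)|\leq|U_\pm(x,y)|+\int_0^y|\pt_yU_\pm|\,dy'\leq(m_\pm/y)^{1/2}+(yk_\pm)^{1/2}.
$$
Optimizing in $y$ gives the second bound. The third follows from the first two and $|u|^4\leq8|u_+|^4+8|u_-|^4$.
\end{proof}

A \emph{weight of width $\ell$} is a function $g(x)=g_0((x-z)/\ell)$ with $g_0$ real and $g_0'\in C_c^\infty(\R)$. In this section, constants depend only on the support of $g_0'$ and on finitely many derivatives of $g_0$. We put
$$
H^\pm_g(u)=\Re(gu,\Lambda_\pm u)-\frac12\int g|u|^4\,dx,\qquad P_g=\frac12(H_g^+-H_g^-),
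$$
and we measure the mass at frequencies below $1/\ell$ by
$$
\mu_\ell(u)^2=\int\frac{|\widehat u(\xi)|^2}{1+\ell|\xi|}\,d\xi\leq M(u).
$$

\begin{lem}\label{lem:comm}
Let $g$ be a weight of width $\ell$.
\begin{enumerate}
\item[(i)] The commutators $[\Lambda_\pm,g]$ and $[|D|,g]$ have norm at most $C/\ell$ on $L^2(\R)$.
\item[(ii)] We have $[\Lambda_-,g]=2ig'\Pi_-+\cR$, where
$$
|\widehat{\cR u}(\xi)|\leq C\ell^{-1/2}(1+\ell|\xi|)^{-3}\mu_\ell(u).
$$
\item[(iii)] We have $|H_g^\pm(u)-\int gh_\pm\,dx|\leq C\ell^{-1}\mu_\ell(u)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
By reflection it suffices to treat $\Lambda_-$. We have $|\widehat{g'}(\zeta)|\leq C(1+\ell|\zeta|)^{-6}$. In Fourier space, $[\Lambda_-,g]$ has the kernel
$$
\frac1{\sqrt{2\pi}}\,\widehat{g'}(\xi-\xi')\,\frac{\Lambda_-(\xi)-\Lambda_-(\xi')}{i(\xi-\xi')} .
$$
The last quotient is bounded, which gives (i). It equals $2i$ if $\xi,\xi'<0$, and it vanishes if $\xi,\xi'>0$. So the kernel of $\cR$ vanishes unless $\xi\xi'<0$. In that case $|\xi-\xi'|=|\xi|+|\xi'|$, and the kernel is bounded by $C(1+\ell|\xi|)^{-3}(1+\ell|\xi'|)^{-3}$. Now (ii) follows from the Cauchy--Schwarz inequality.

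For (iii), we may assume by density that $\widehat u\in C_c^\infty(\R\setminus\{0\})$. Green's formula gives
$$
\Re(gu,\Lambda_-u)=2\int gk_-\,dx-\iint g''|U_-|^2\,dx\,dy+2\Re(gu_+,|D|u_-).
$$
Each of the last two terms is bounded by
$$
C\iint|\widehat{g'}(\xi-\xi')|\,\frac{|\xi-\xi'|}{|\xi|+|\xi'|}\,|\widehat u(\xi)||\widehat u(\xi')|\,d\xi\,d\xi' .
$$
The fraction is at most $(1+\ell|\xi-\xi'|)(1+\ell|\xi|)^{-1/2}(1+\ell|\xi'|)^{-1/2}$, so Young's inequality yields (iii).
\end{proof}

We now let the weight move. Let $z(t)$ and $\ell(t)>0$ be $C^1$-functions with $|\dot z|,|\dot\ell|\leq2$, and set
\be\label{eq:chi}
\chi(t,x)=g_0\Big(\frac{x-z(t)}{\ell(t)}\Big),\qquad s(t,x)=\dot z+\dot\ell\,\frac{x-z}{\ell}.
\ee
Then $\chi_t=-s\chi_x$, so $s$ is the local speed of the weight. The next identity is the key to both theorems.

\begin{prop}\label{prop:flux}
Let $u$ be an $H^{1/2}$-solution of \eqref{HW}. Then $t\mapsto H_\chi^\pm(u(t))$ is locally Lipschitz, and for almost every $t$,
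\be\label{eq:flux}
\pm\frac{d}{dt}H_\chi^\pm=\int\chi_x\Big(2(1\mp s)k_\pm+\frac{1\pm s}{2}|u|^4-2\Re(\overline{u_\pm}F)\Big)dx+O(\Err_\ell),
\ee
where $\Err_\ell=\ell^{-2}\mu_\ell(u)^2+\ell^{-3/2}\mu_\ell(u)\|u\|_{L^3}^3$.
\end{prop}

\begin{proof}
All terms in the time-integrated form of \eqref{eq:flux} are continuous on $H^{1/2}$. By Lemma \ref{lem:cont} we may therefore assume that $u$ is an $H^2$-solution. By reflection we treat only $H^-_\chi$.

The equation says that $\dot u:=(\pt_t+\pt_x)u$ equals $-i(\Lambda_-u-F)$. Differentiating in the frame that moves with speed one, we obtain
$$
\frac d{dt}H^-_\chi=H^-_{\chi_t+\chi_x}+2\Re\big(\chi(\Lambda_-u-F),\dot u\big)+\Re\big([\Lambda_-,\chi]u,\dot u\big).
$$
The middle term equals $2\Re(i\chi\dot u,\dot u)=0$. By Lemma \ref{lem:comm}(ii), the last term is
$$
-2\Re(\chi_xu_-,\Lambda_-u_-)+2\Re(\chi_xu_-,F)+\Re(\cR u,\dot u).
$$
The same lemma gives $\|\cR u\|_{L^\infty}\leq C\ell^{-3/2}\mu_\ell$ and $|(\cR u,\Lambda_-u)|\leq C\ell^{-2}\mu_\ell^2$. Hence $(\cR u,\dot u)=O(\Err_\ell)$.

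Both $\ell\chi_t$ and $\ell\chi_x$ are weights of width $\ell$, with uniform constants. We apply Lemma \ref{lem:comm}(iii) to $u$ and to $u_-$, and find
$$
\frac d{dt}H^-_\chi=\int\Big((\chi_t+\chi_x)h_--4\chi_xk_-+2\chi_x\Re(\overline{u_-}F)\Big)dx+O(\Err_\ell).
$$
Since $\chi_t=-s\chi_x$, this is \eqref{eq:flux}.
\end{proof}

We combine the two identities \eqref{eq:flux} and use $\Re(\overline{u_+}F)+\Re(\overline{u_-}F)=|u|^4$. Up to errors $O(\Err_\ell)$, this gives
\begin{align}
\frac d{dt}P_\chi&=\int\chi_x\Big(k-\frac12|u|^4-s(k_+-k_-)\Big)dx,\label{eq:fluxP}\\
\frac d{dt}(H^+_\chi+H^-_\chi)&=\int\chi_x\Big(2(1-s)k_+-2(1+s)k_-+(s-2)|u|^4+4\Re(\overline{u_-}F)\Big)dx.\label{eq:fluxE}
\end{align}

\begin{prop}\label{prop:mono}
There is an absolute constant $c_0>0$ such that the following holds. Suppose that $\chi_x\geq0$, and that $|s|\leq s_0<1$ and $m_\pm\leq c_0(1-s_0)^4$ on the support of $\chi_x$. Then
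$$
\pm\frac d{dt}H^\pm_\chi\geq\frac{1-s_0}{4}\int\chi_x|u|^4\,dx-C\,\Err_\ell .
$$
\end{prop}

\begin{proof}
By Young's inequality and Lemma \ref{lem:point},
$$
2|u_\pm||u|^3\leq\frac{1-s_0}4|u|^4+\frac{C\,m_\pm}{(1-s_0)^3}\,k_\pm\leq\frac{1-s_0}4|u|^4+2(1-s_0)k_\pm
$$
on the support of $\chi_x$, if $c_0$ is small. We insert this into \eqref{eq:flux}.
\end{proof}

For the rest of the paper we fix the profile $\chi_0=\sin^2\vartheta$. Here $\vartheta$ is smooth, vanishes on $(-\infty,-\frac12]$, equals $\frac\pi2$ on $[\frac12,\infty)$, and satisfies $\vartheta'>0$ in between.

\section{Formation of Solitary Waves from Small Data}

In this section $0<M=M(u_0)<m_0$, where $m_0\leq1/12$ is a small absolute constant. Lemma \ref{lem:point} gives
\be\label{eq:small}
k-\tfrac12|u|^4\geq\tfrac12k,\qquad V\leq6MK,\qquad K\leq4E .
\ee
In particular, $u$ is global and bounded in $H^{1/2}$. Constants $c,C$ are absolute, while $C_u$ may depend on $u$.

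\subsection{Trapping of Negative Null Energy}
For $R\geq1$ and $z\in\R$, consider
$$
\chi^{R,z}(t,x)=\chi_0\Big(\frac{x-z}{R+t}\Big),\qquad t\geq0 .
$$
Its local speed satisfies $|s|\leq1/2$ on the support of its derivative. For small $m_0$, Lemma \ref{lem:point} and Proposition \ref{prop:mono} show that $\chi=\chi^{R,z}$ satisfies
\be\label{eq:diss}
\frac d{dt}H^-_\chi+\frac18\int\chi_x|u|^4\,dx\leq C\,\Err_{R+t}\leq C_u(R+t)^{-3/2}.
\ee
Since $H^-_\chi(u(t))$ is bounded, it has a limit as $t\to+\infty$. We say that $u$ is \emph{trapped} if this limit is negative for some $R$ and $z$, either for $u$ or for its reflection $u(t,-x)$.

\begin{prop}\label{prop:trap}
If $xu_0\in H^{1/2}(\R)$, then $u$ is trapped.
\end{prop}

\begin{proof}
Suppose that $u$ is not trapped. We study the function
$$
\beta(t)=\|u_0\|_{L^1}+\int_0^t\|u(t')\|_{L^3}^3\,dt' .
$$
Note that $\beta(t)\leq C_u(1+t)$, and that $|\widehat u(t,\xi)|\leq\beta(t)$ by Duhamel's formula. Below, $o(1)$ refers to the limit $R\to\infty$.

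\subsubsection*{Step 1: Spreading of the mass}
Choose $g_0\in C_c^\infty(\R)$ with $|g_0(x)|\leq|x|$ and $g_0(x)=x$ near $0$, and let $g_n=ng_0(\cdot/n)$. The equation for $g_nu$ and Lemma \ref{lem:comm}(i) give
$$
\frac d{dt}\|g_nu\|_{L^2}\leq\|[|D|,g_n]u\|_{L^2}\leq CM^{1/2}.
$$
Letting $n\to\infty$, we find
\be\label{eq:xu}
\|xu(t)\|_{L^2}\leq\|xu_0\|_{L^2}+CM^{1/2}t .
\ee
For large $t$, half of the mass therefore lies in $|x|\leq Ct$. H\"older's inequality yields $\|u(t)\|_{L^3}^3\geq cM^{3/2}t^{-1/2}$, and hence
\be\label{eq:blow}
b:=\limsup_{t\to\infty}\frac{\beta(t)}{\sqrt t}\geq cM^{3/2}.
\ee

\subsubsection*{Step 2: A space-time estimate}
Let $z\geq R$ and $\chi=\chi^{R,z}$. At $t=0$, the function $R\chi/x$ is bounded in $W^{1,\infty}$ uniformly in $R$ and $z$, and it vanishes for $x\leq R/2$. Since $xu_0\in H^{1/2}$ and $C_c^\infty$ is dense, we get $R\|\chi u_0\|_{H^{1/2}}=o(1)$. Thus $RH^-_\chi(u_0)\leq o(1)$, uniformly in $z\geq R$. The limit of $H^-_\chi(u(t))$ is nonnegative by assumption, so \eqref{eq:diss} gives
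$$
R\int_0^\infty\!\!\int\chi_x|u|^4\,dx\,dt\leq C\cI(R)+o(1),\qquad\mbox{where }\ \cI(R)=R\int_0^\infty\Err_{R+t}\,dt .
$$
On the box $B_j=\{3R\leq t\leq6R,\ |x-jR|\leq R\}$ with $j\geq1$, we have $R\,\pt_x\chi^{R,jR}\geq c$. We use the reflected solution for $j\leq-1$, and conclude that
$$
\sup_{j\in\mathbb Z\setminus\{0\}}\iint_{B_j}|u|^4\leq C\cI(R)+o(1).
$$
These boxes cover $[3R,6R]\times\R$. For large $R$, the bound \eqref{eq:xu} shows that $\sum_jj^2\iint_{B_j}|u|^2\leq CMR$. We apply the Cauchy--Schwarz inequality on each box and then in $j$. For $R\geq R_0(u)$, this gives
\be\label{eq:inc}
\beta(6R)-\beta(3R)\leq C(MR)^{1/2}\big(\cI(R)+o(1)\big)^{1/2}.
\ee
On the other hand, let $\nu(R)=\sup_{t\geq0}\mu_{R+t}(u(t))\leq M^{1/2}\leq 1$. An integration by parts yields
\be\label{eq:I}
\cI(R)\leq\nu(R)^2+\frac32\,\nu(R)\,R\int_0^\infty(R+t)^{-5/2}\beta(t)\,dt .
\ee

\subsubsection*{Step 3: The number $b$ is finite}
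Suppose that $\beta(t)\leq A(1+t)^\gamma$ for all $t\geq0$, with $\frac12\leq\gamma\leq1$. Then \eqref{eq:I} gives $\cI(R)\leq1+3AR^{\gamma-1/2}$. We sum \eqref{eq:inc} over dyadic values of $R$ and obtain
$$
\beta(t)\leq C_u(1+A)^{1/2}(1+t)^{\gamma/2+1/4},
$$
with $C_u$ independent of $A$ and $\gamma$. We iterate this, starting from $\gamma=1$. The constants stay bounded and the exponents tend to $\frac12$. Hence $b<\infty$.

\subsubsection*{Step 4: Conclusion}
We now have $\beta(t)\leq(b+o(1))(R+t)^{1/2}$, uniformly in $t\geq0$. In the definition of $\mu_\ell$ we split the integral at $|\xi|=M^{-2}/\ell$, and we use $|\widehat u|\leq\beta$ for the low frequencies. This gives
$$
\mu_\ell(u(t))^2\leq\frac{2\beta(t)^2}{\ell}\log(1+M^{-2})+M^3 .
$$
Since $M^3\leq Cb^2$ by \eqref{eq:blow}, it follows that $\nu(R)^2\leq Cb^2\log(1/M)+o(1)$. By \eqref{eq:I}, the same bound holds for $\cI(R)$. Summing \eqref{eq:inc} dyadically once more, we arrive at
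$$
b\leq C\big(M\log(1/M)\big)^{1/2}\,b .
$$
For small $m_0$, this contradicts $0<b<\infty$.
\end{proof}

The next lemma shows that negative null energy cannot travel on or ahead of the light cone. Fix $\psi_0\in C_c^\infty(-3,3)$ with $0\leq\psi_0\leq1$ and $\psi_0=1$ on $[-2,2]$, and put $\psi^\eta(t,x)=\psi_0((x-t)/(\eta t))$.

\begin{lem}\label{lem:cone}
For every $\sigma>1$ and every $0<\eta\leq1/8$,
$$
\lim_{t\to\infty}\int_{x>\sigma t}k\,dx=0,\qquad \limsup_{t\to\infty}\int\psi^\eta h_-\,dx\geq-12\,\eta E(u_0).
$$
\end{lem}

\begin{proof}
Choose $0<\kappa\leq1/3$ with $1+2\kappa\leq\sigma$. In \eqref{eq:chi} we take $g_0=\chi_0$, $z=(1+\kappa)(R+t)$ and $\ell=\kappa(R+t)$. Then $1\leq s\leq3/2$ on the support of $\chi_x$. There, the bracket in \eqref{eq:fluxE} is at most
$$
-4k_--\tfrac12|u|^4+4|u_-||u|^3\leq(-4+CM)k_-\leq0 .
$$
By Lemma \ref{lem:comm}(iii) and \eqref{eq:small}, we deduce that $\sup_{t\geq0}\int\chi k\,dx\to0$ as $R\to\infty$. For fixed $R$ and large $t$ we have $\chi=1$ on $x>\sigma t$. This proves the first claim.

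Next, we take $g_0'=\psi_0$, $z=t$ and $\ell=\eta t$ for $t\geq1$. Then $|s-1|\leq3\eta$ on the support of $\chi_x$, and \eqref{eq:fluxP} gives
$$
\eta t\,\frac d{dt}P_\chi\leq\int\psi^\eta h_-\,dx+3\eta K+C_u(\eta t)^{-1/2}.
$$
If the second claim failed, then $K\leq4E$ would imply that $P_\chi\to-\infty$. But $P_\chi$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{thm:form}}
Let $\mathcal O$ be the set of data with $0<M(u_0)<m_0$ whose solution is trapped. By Proposition \ref{prop:trap}, it contains all such data with $xu_0\in H^{1/2}$. In particular, it is dense. The constant $C_u$ in \eqref{eq:diss} depends only on $\|u_0\|_{H^{1/2}}$. So a solution is trapped as soon as $H^-_\chi(u(t_1))<-2C_u(R+t_1)^{-1/2}$ at one time $t_1$, and every trapped solution satisfies such an inequality, possibly after a reflection. By Lemma \ref{lem:cont}(ii), the set $\mathcal O$ is open.

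Now let $u_0\in\mathcal O$. After a reflection if necessary, Lemma \ref{lem:comm}(iii) provides $\chi=\chi^{R,z}$ and $\gamma>0$ with
$$
\lim_{t\to\infty}\int\chi h_-\,dx=-\gamma .
$$
Since $h_-\geq-\frac12|u|^4$ and $u(t)\neq0$ is continuous in $L^4$, claim (i) follows. We prove (ii) in three steps.

\subsubsection*{Step 1: A profile with negative null energy}
Fix $0<\eta\leq1/8$ with $12\eta E(u_0)<\gamma$. For large $t$, we have $\chi=1$ on the support of $\psi^\eta$. By Lemma \ref{lem:cone} there are times $t_n\to\infty$ such that the functions $g_n=(\chi-\psi^\eta)(t_n,\cdot)$ satisfy
$$
0\leq g_n\leq1,\qquad\|g_n'\|_{L^\infty}\to0,\qquad\limsup_{n\to\infty}\int g_nh_-(u(t_n))\,dx<0 .
$$
We apply the profile decomposition of Lemma \ref{lem:prof} to $u(t_n)$. We may assume that $g_n(x_n^j)\to g^j$ for each $j$. Then $\int g_n|u(t_n)|^4\to\sum_jg^j\|\phi^j\|_{L^4}^4$. Weak lower semicontinuity on bounded intervals around the points $x_n^j$ gives
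$$
\liminf_{n\to\infty}\int g_nk_-(u(t_n))\,dx\geq\sum_jg^j\int k_-(\phi^j)\,dx .
$$
Hence $\sum_jg^jH^-(\phi^j)<0$, and there is an index $j$ with $g^j>0$ and $H^-(\phi^j)<0$. For large $n$, the point $x_n^j$ satisfies $x_n^j\geq z-(R+t_n)/2$ and $|x^j_n-t_n|>2\eta t_n$. Since $\phi^j\neq0$, the first part of Lemma \ref{lem:cone} excludes $x_n^j>(1+2\eta)t_n$. Thus $\limsup|x^j_n|/t_n\leq1-2\eta$.

\subsubsection*{Step 2: A compact solution}
Let $\cA$ be the set of all weak limits of sequences $u(t_n,\cdot+x_n)$ with $t_n\to\infty$ and $\limsup|x_n|/t_n\leq1-2\eta$. This set is bounded, weakly closed and translation invariant, and its elements have mass less than $m_0$. By Lemma \ref{lem:cont}(i), it is invariant under the flow. Define
$$
\Theta=\sup_{\phi\in\cA\setminus\{0\}}\frac{-H^-(\phi)}{M(\phi)+2E(\phi)} .
$$
By \eqref{eq:small}, the quotient is at most $6K(\phi)$. Together with Step 1, this shows that $0<\Theta<\infty$. The conserved functional
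$$
\Phi=H^-+\Theta(M+2E)=q-(1+\Theta)V,\qquad q(\phi)=\big(\phi,(\Lambda_-+\Theta+\Theta|D|)\phi\big),
$$
is nonnegative on $\cA$, and $q^{1/2}$ is equivalent to the $H^{1/2}$-norm. Let $\cZ$ be the set of nonzero $\phi\in\cA$ with $\Phi(\phi)=0$. On $\cZ$ we have $\Theta K\leq(1+\Theta)V\leq6(1+\Theta)MK$, so the mass is bounded below there.

Consider any sequence $\phi_n\in\cA$ with $\Phi(\phi_n)\to0$. Its profiles $\phi^j$ belong to $\cA$, and
$$
\Phi(\phi_n)=\sum_{j\leq J}\Phi(\phi^j)+q(r_n^J)-(1+\Theta)\sum_{j>J}V(\phi^j)+o(1).
$$
We let $n\to\infty$ and then $J\to\infty$. It follows that every nonzero profile lies in $\cZ$, so that there are only finitely many. It also follows that $\phi_n$ is the sum of its translated profiles up to $o(1)$ in $H^{1/2}$.

A maximizing sequence for $\Theta$ satisfies $\Phi(\phi_n)\to0$ and $\liminf K(\phi_n)\geq\Theta/6$. Hence $\cZ$ is nonempty. Choose $\phi\in\cZ$ with $M(\phi)<2\inf_{\cZ}M$, and let $w$ be the solution with $w(0)=\phi$. Then $w(t)\in\cZ$ for all $t$. Every sequence $w(t_n)$ therefore has exactly one nonzero profile, and a subsequence converges strongly after translation. If $y(t)$ is a median of the density $|w(t)|^2$, then $\{w(t,\cdot+y(t))\}$ is precompact. The weak convergence claimed in (ii) holds with $\sigma=1-\eta$, by the definition of $\cA$ and Lemma \ref{lem:cont}(i).

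\subsubsection*{Step 3: The speed}
Write $E=E(w)$ and $P=P(w)$. Since $H^-(w)<0$, we have $P>2E>0$. Thus $v=2E/P\in(0,1)$.

Let $g=g_0(\cdot/\ell)$ be a nondecreasing weight with $g_0(x)=x$ for $|x|\leq1$. By compactness, the densities $k_\pm$ and $|w|^4$ of $w(t)$ are uniformly tight around $y(t)$. Lemma \ref{lem:comm}(iii) and \eqref{eq:fluxP} with $s=0$ show that, as $\ell\to\infty$ and uniformly in $t$,
$$
P_g(w(t))=P\,g_0\Big(\frac{y(t)}\ell\Big)+o(1),\qquad \ell\,\frac d{dt}P_g(w(t))=2E\,g_0'\Big(\frac{y(t)}\ell\Big)+o(1).
$$
We take $\ell=A|T|$ and let $|T|\to\infty$. A first integration gives $|g_0(y(t)/\ell)|\leq C_u/A+o(1)$ for $|t|\leq|T|$. If $A$ is fixed and large, this forces $|y(t)|<\ell$. A second integration then gives $Py(T)=2ET+o(|T|)$. Hence $w$ is a coherent wave with speed $v$, and Theorem \ref{thm:form} is proved. \qed

\section{Stability of Trains of Traveling Solitary Waves}

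\subsection{Preliminaries}
Every $Q\in\cG(v,\omega)$ satisfies $2E(Q)=vP(Q)$, because $T_v(Q)=V(Q)$. We also need the identity
\be\label{eq:vir}
(Q,\sgn(D)Q)=vM(Q),
\ee
which holds for all $H^{1/2}$-solutions of \eqref{eq:Q} by \cite[Lemma 2.1]{BGLV}.

\begin{lem}\label{lem:gs}
Let $v$ be a regular speed, let $\omega>0$, and put $P_*=-\omega\cM'(v)$.
\begin{enumerate}
\item[(i)] We have $P(Q)=P_*\neq0$ for all $Q\in\cG(v,\omega)$.
\item[(ii)] If $u_n$ is bounded in $H^{1/2}$ and $(M,P,2E)(u_n)\to(\cM(v),P_*,vP_*)$, then a subsequence converges in $H^{1/2}$, after translation, to an element of $\cG(v,\omega)$.
\item[(iii)] The set $\cG(v,\omega)$ is compact in $H^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Using $Q$ as a test function in \eqref{eq:GN}, we obtain
$$
\cM(v')\leq\cM(v)-(v'-v)P(Q)/\omega\quad\mbox{for all }|v'|<1 .
$$
Hence $P(Q)=P_*$. Suppose that $P_*=0$. Then $\cM(0)\leq\cM(v)$, and equality holds because $\cM$ is even and concave. Thus $Q\in\cG(0,\omega)$ as well. Subtracting the two equations \eqref{eq:Q} gives $v\pt_xQ=0$, which is impossible.

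For (ii), we may assume that $T_v(u_n)$ and $V(u_n)$ converge. They have the same limit $T$, and $T\geq(1-|v|)|P_*|>0$. With the profiles from Lemma \ref{lem:prof},
$$
T=\sum_jV(\phi^j)\leq\sum_j\frac{M(\phi^j)}{\cM(v)}\,T_v(\phi^j),\qquad\sum_jT_v(\phi^j)\leq T,\qquad\sum_jM(\phi^j)\leq\cM(v).
$$
So there is a single nonzero profile $\phi$, and it satisfies $M(\phi)=\cM(v)$ and $T_v(\phi)=V(\phi)=T$. In particular, the convergence is strong. A translate of $\phi$ lies in $\cG(v,\omega')$ for some $\omega'>0$, and (i) shows that $\omega'=\omega$.

Finally, $\cG(v,\omega)$ is closed and bounded. We apply (ii) to a sequence in this set. The half-line condition keeps the translations bounded, which proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:train}}
Fix $0<\eta\leq1/20$ with $20\eta\leq v_{j+1}-v_j$ for all $j$. Put $\lambda(t)=L+t$ and $y_j(t)=a_j+v_jt$, so that $y_{j+1}-y_j\geq20\eta\lambda$. Define
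$$
\Sigma(t)=\Big\{\sum_jQ_j(\cdot-x_j):\ Q_j\in\cG_j,\ |x_j-y_j(t)|\leq\eta\lambda(t)\Big\}.
$$
This set is compact, and the $H^{1/2}$-distance $d(t)$ from $u(t)$ to $\Sigma(t)$ is continuous in $t$. The solution cannot blow up while $d(t)$ is bounded. Since $\eta$ is arbitrarily small, it suffices to prove the following for all sufficiently small $\eps>0$: if $\delta$ is small and $L$ is large, then $d(t)<\eps$ for all $t\geq0$.

Suppose that this fails. Then there is a sequence of solutions with $\delta\to0$ and $L\to\infty$, and with times $\tau>0$ such that $d(t)\leq\eps$ on $[0,\tau]$ and $d(\tau)=\eps$. We suppress the index of the sequence and pass to subsequences freely. The symbol $o(1)$ refers to this sequence and is uniform on $[0,\tau]$. Constants may depend on $\eta$ and on the $v_j,\omega_j$, but not on $\eps$.

For $t\in[0,\tau]$, let $\sum_jQ_j^t(\cdot-x_j(t))$ be a point of $\Sigma(t)$ nearest to $u(t)$. Since the sets $\cG_j$ are compact, the densities of the profiles $Q_j^t$ are uniformly tight. We use this without further comment.

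\subsubsection*{Step 1: The positions}
Let $g=g_0((x-y_j)/\lambda)$, where $g_0\in C_c^\infty(-4\eta,4\eta)$ and $g_0(x)=x$ for $|x|\leq2\eta$. By Lemma \ref{lem:comm}(ii), we have $i[|D|,g]=g_x\sgn(D)+i\cR$ with $\|\cR u\|_{L^2}\leq C\lambda^{-1}\mu_\lambda(u)$. Moreover $\mu_\lambda(u)\leq\eps+o(1)$. Therefore
$$
\frac d{dt}\int\lambda g|u|^2\,dx=\int(\lambda g)_t|u|^2\,dx+\Re\big(u,\lambda g_x\sgn(D)u\big)+O(\eps)+o(1).
$$
The functions $(\lambda g)_t$ and $\lambda g_x$ are bounded. Within distance $\eta\lambda$ of $x_j(t)$ they equal $-v_j$ and $1$, and within the same distance of the other $x_i(t)$ they vanish. By \eqref{eq:vir}, the right side is $O(\eps)+o(1)$. On the other hand,
$$
\int g|u|^2\,dx=\cM(v_j)\,\frac{x_j(t)-y_j(t)}{\lambda(t)}+O(\eps)+o(1),
$$
and this integral is $o(1)$ at $t=0$. For small $\eps$, we conclude that
\be\label{eq:pos}
|x_j(\tau)-y_j(\tau)|\leq(C\eps+o(1))\lambda(\tau)\leq\tfrac12\eta\lambda(\tau).
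\ee

\subsubsection*{Step 2: Exchange of null energy}
For $1\leq j<N$, let $\chi_j=\chi_0((x-z_j)/\ell)$ with
$$
\ell(t)=L^{-1/6}\lambda(t),\qquad z_j(t)=\tfrac12\big(y_j(t)+y_{j+1}(t)\big)+\alpha_j\lambda(t).
$$
By averaging, we can choose the constants $|\alpha_j|\leq\eta$ so that
\be\label{eq:pigeon}
\int_{|x-z_j(\tau)|\leq\ell(\tau)}|u(\tau)|^4\,dx\leq CL^{-1/6}=o(1).
\ee
On the support of $\pt_x\chi_j$, the local speed lies in $(v_j,v_{j+1})$, and the distance to all the $x_i(t)$ is at least $7\eta\lambda$.

We claim that $m_\pm^{1/2}\leq\eps+o(1)$ on this support. Indeed, $m_\pm^{1/2}(x)$ is a seminorm in $u$ that is bounded by $\|u\|_{L^2}$. It tends to zero as $|x|\to\infty$ if $\widehat u\in C_c^\infty(\R\setminus\{0\})$. By density, it does so uniformly on compact subsets of $L^2$, and the claim follows.

For small $\eps$, Proposition \ref{prop:mono} thus applies with $s_0=\max_j|v_j|$. The errors satisfy $\int_0^\tau\Err_\ell\,dt\leq CL^{-1/4}=o(1)$. Consequently,
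$$
A_j=\lim\big[H^+_{\chi_j}(u(t))\big]_{t=0}^{t=\tau}\geq0,\qquad B_j=-\lim\big[H^-_{\chi_j}(u(t))\big]_{t=0}^{t=\tau}\geq0 .
$$
By Lemma \ref{lem:gs}(i), the momentum takes a constant value $P_i\neq0$ on $\cG_i$, and there $H^\pm=(v_i\pm1)P_i$. So Lemma \ref{lem:comm}(iii) gives
$$
H^\pm_{\chi_j}(u(t))=\sum_{i>j}(v_i\pm1)P_i+O(\eps)+o(1),
$$
and the term $O(\eps)$ is absent at $t=0$. Hence $S:=\sum_j(A_j+B_j)\leq C\eps$. We set $A_0=B_0=A_N=B_N=0$.

\subsubsection*{Step 3: The mass forbids any exchange}
At time $\tau$, we split the constant $1$ as
$$
\theta_1^2=1-\chi_1,\qquad\theta_i^2=\chi_{i-1}-\chi_i\ \ (1<i<N),\qquad\theta_N^2=\chi_{N-1},
$$
with $\theta_1=1$ if $N=1$. By the choice of $\chi_0$, each $\theta_i\geq0$ is a product of at most two weights of width $\ell$. Let $u_i=\theta_iu(\tau)$. Lemma \ref{lem:comm}(i) and \eqref{eq:pigeon} show that $H^\pm(u_i)=H^\pm_{\theta_i^2}(u(\tau))+o(1)$. Since $H^\pm$ are conserved, we get
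$$
H^+(u_i)\to(v_i+1)P_i+A_{i-1}-A_i,\qquad H^-(u_i)\to(v_i-1)P_i+B_i-B_{i-1}.
$$
Let $M_i'$, $P_i'$ and $E_i'$ be the limits of the mass, momentum and energy of $u_i$. Then $P_i'=P_i+O(S)$. Put $v_i'=2E_i'/P_i'$. From $2E-vP=\frac{1-v}2H^++\frac{1+v}2H^-$ we obtain
\be\label{eq:dv}
v_i'-v_i=\frac{(1-v_i)(A_{i-1}-A_i)+(1+v_i)(B_i-B_{i-1})}{2P_i'} .
\ee
In particular, $|v_i'|<1$ for small $\eps$. By the definition of $v_i'$, we have $T_{v_i'}(u_i)-V(u_i)\to0$, while $\liminf T_{v_i'}(u_i)\geq(1-|v_i'|)|P_i'|>0$. Hence \eqref{eq:GN} yields $M_i'\geq\cM(v_i')$. By conservation of mass,
\be\label{eq:mass}
\sum_i\cM(v_i')\leq\sum_iM_i'=\sum_i\cM(v_i).
\ee

We now expand $\cM$ at $v_i$, using $\cM'(v_i)=-P_i/\omega_i$ and \eqref{eq:dv}. Summation by parts gives
\begin{multline*}
\sum_i\big(\cM(v_i')-\cM(v_i)\big)\geq\frac12\sum_{j=1}^{N-1}A_j\Big(\frac{1-v_j}{\omega_j}-\frac{1-v_{j+1}}{\omega_{j+1}}\Big)\\
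+\frac12\sum_{j=1}^{N-1}B_j\Big(\frac{1+v_{j+1}}{\omega_{j+1}}-\frac{1+v_j}{\omega_j}\Big)-\rho(\eps)S,
\end{multline*}
where $\rho(\eps)\to0$ as $\eps\to0$. Condition \eqref{eq:cone} says precisely that the coefficients of all $A_j$ and $B_j$ are positive. For small $\eps$, inequality \eqref{eq:mass} therefore forces $S=0$. It follows that $P_i'=P_i$ and $v_i'=v_i$. Then $M_i'\geq\cM(v_i)$ and \eqref{eq:mass} give $M_i'=\cM(v_i)$ for all $i$.

\subsubsection*{Step 4: Conclusion}
By Lemma \ref{lem:gs}(ii), there are $Q_i'\in\cG_i$ and $x_i'\in\R$ with
$$
\|u_i-Q_i'(\cdot-x_i')\|_{H^{1/2}}=o(1).
$$
Also, $u_i$ lies within $\eps+o(1)$ of $Q_i^\tau(\cdot-x_i(\tau))$ in $L^2$. For small $\eps$, this implies $|x_i'-x_i(\tau)|\leq C$. By \eqref{eq:pos}, the sum $\sum_iQ_i'(\cdot-x_i')$ belongs to $\Sigma(\tau)$. Moreover, $\theta_i=1$ on an interval around $x_i'$ whose radius tends to infinity. Therefore
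$$
u(\tau)=\sum_i\theta_iu_i=\sum_iQ_i'(\cdot-x_i')+o(1)\quad\mbox{in }H^{1/2}.
$$
This contradicts $d(\tau)=\eps$ and proves Theorem \ref{thm:train}. \qed

\appendix

\section{Some Technical Results}

The first lemma is based on Yudovich's uniqueness argument, as in \cite[Appendix D]{KLR}.

\begin{lem}\label{lem:cont}
Let $u$ be an $H^{1/2}$-solution of \eqref{HW} on a compact interval $I\ni0$, and let $u_n$ be further solutions.
\begin{enumerate}
\item[(i)] If $u_n$ is bounded in $L^\infty(I;H^{1/2})$ and $u_n(0)\weakto u(0)$, then $u_n(t)\weakto u(t)$ in $H^{1/2}$ for all $t\in I$.
\item[(ii)] If $u_n(0)\to u(0)$ in $H^{1/2}$, then for large $n$ the solutions $u_n$ exist on $I$ and are bounded in $L^\infty(I;H^{1/2})$. Moreover, $u_n(t)\to u(t)$ in $H^{1/2}$ for all $t\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the derivatives $\pt_tu_n$ are bounded in $L^\infty(I;H^{-1/2})$. By the theorems of Arzel\`a--Ascoli and Rellich, every subsequence has a further subsequence that converges, weakly at each time, to a weak solution $\tilde u\in L^\infty(I;H^{1/2})$ with $\tilde u(0)=u(0)$. Let $f=\|u-\tilde u\|_{L^2}^2$. H\"older's inequality and the bound $\|\phi\|_{L^r}\leq C\sqrt r\,\|\phi\|_{H^{1/2}}$ give
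$$
|f'|\leq C\int(|u|^2+|\tilde u|^2)|u-\tilde u|^2\,dx\leq C_1rf^{1-1/r}\quad\mbox{for all }r\geq2,
$$
with $C_1$ independent of $r$. Thus $f(t)\leq(C_1|t|)^r$. Letting $r\to\infty$ shows that $f=0$ for $C_1|t|<1$, and by iteration on all of $I$.

For (ii), let $B$ be the supremum of $\|u_n\|_{H^{1/2}}$ between the times $0$ and $t$. Duhamel's formula gives $\|u_n(t)-e^{-it|D|}u_n(0)\|_{L^2}\leq C|t|B^3$. Since $V\leq6MK$, we get
$$
K(u_n(t))=2E(u_n(0))+V(u_n(t))\leq2E(u_n(0))+C\|u_n(0)\|_{H^{1/2}}^4+Ct^2B^8 .
$$
A continuity argument bounds $u_n$ on a time interval whose length depends only on a bound for $\|u_n(0)\|_{H^{1/2}}$. On this interval, (i) gives weak convergence. Conservation of mass improves this to convergence in $L^2$, and hence in $L^4$. Conservation of energy then gives convergence in $H^{1/2}$. Since $u$ is bounded on $I$, finitely many such steps cover $I$.
\end{proof}

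The second lemma is the standard profile decomposition with respect to translations; see \cite{Ge,HK}. It is obtained by extracting weak limits successively and using the inequality $\|\phi\|_{L^4}^4\leq C\|\phi\|_{H^{1/2}}^2\sup_a\|\phi\|_{L^2(a,a+1)}^2$.

\begin{lem}\label{lem:prof}
Let $u_n$ be bounded in $H^{1/2}(\R)$. After passing to a subsequence, there are profiles $\phi^j\in H^{1/2}(\R)$, possibly zero, and points $x_n^j$ such that $|x_n^j-x_n^{j'}|\to\infty$ for $j\neq j'$ and $u_n(\cdot+x_n^j)\weakto\phi^j$. The remainders $r_n^J=u_n-\sum_{j\leq J}\phi^j(\cdot-x_n^j)$ satisfy
$$
\lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_{L^4}=0 .
$$
Moreover, $V(u_n)\to\sum_jV(\phi^j)$. For each $J$ and each bounded translation invariant Hermitian form $q$ on $H^{1/2}(\R)$,
$$
q(u_n)=\sum_{j\leq J}q(\phi^j)+q(r_n^J)+o(1)\quad\mbox{as }n\to\infty .
$$
\end{lem}

\end{document}
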